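# Polynomial normal forms for analytic almost periodic difference equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha$ be irrational with
$$\lim_{n\to\infty}|\sin\pi\alpha n|^{-1/n}=1 .$$
We classify up to analytic conjugacy all equations $Y_{n+1}=A(x+n\alpha)Y_n$, with $A:\mathbb R/\mathbb Z\to SL(2,\mathbb R)$ analytic, which are critical or non-uniformly hyperbolic. Each is conjugate to one in which $A$ is a trigonometric polynomial whose degree is Avila's acceleration. This polynomial is a product of rotations by $\pm\pi x$, Schrödinger matrices and constants, and it is unique up to a cyclic rearrangement of the factors. The condition on $\alpha$ is necessary. It follows that an analytic Schrödinger equation of Type I has a reflection symmetry, whether or not its potential is even. The same method extends Riedel's theorem on exponentially decaying eigenvectors to analytic potentials. For every quadratic irrational $\alpha$ it also produces a family of normal forms whose rotation number varies while no gap opens.

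## Introduction

In [R], Riedel showed that every point in the spectrum of an almost Mathieu operator with a non-real phase and large coupling is an eigenvalue, after a real translation of the phase. He also showed that the eigenvalue problem is essentially determined by two complex numbers. His proofs depend on an algebraic identity which is peculiar to the cosine. One would like to know how much of this finite-dimensional structure is present for an arbitrary analytic potential, and whether any of it remains at real phases.

The natural form of this question is the classification of the transfer matrices $A(x)$ under analytic changes of variables $B(x+\alpha)^{-1}A(x)B(x)$. Avila [A] attached to $A$ an integer $\kappa\ge0$, its acceleration. If $\kappa=0$, then $A$ is uniformly hyperbolic or subcritical, and reducibility theory compares it with a constant matrix (see [E]). If $\kappa\geq1$, then $A$ is critical or non-uniformly hyperbolic, and no constant can serve as a model. This second case contains Anderson localization and the metal-insulator transition. Its two classical examples are due to Herman [H]: Schrödinger matrices with trigonometric polynomial potentials, and rotations multiplied by a constant hyperbolic matrix.

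We prove that products of these two examples account for everything. Under the diophantine condition of [R], every $A$ with $\kappa\ge1$ is analytically conjugate to a trigonometric polynomial of degree exactly $\kappa$ (Theorem 2.3). In the new coordinates Herman's lower bound for the Lyapunov exponent is an equality. The polynomial factors into pieces of Herman's two kinds, and two such products are conjugate only if one is a cyclic rearrangement of the other (Theorems 3.2 and 3.3). Thus the conjugacy classes have finitely many moduli, and we obtain complete invariants. There is no assumption on the size of the potential or on the rotation number. For a Schrödinger equation with $\kappa=1$ there are just two explicit models. Both have a reflection symmetry, which the original equation inherits.

Paragraph 1 diagonalizes the equation at non-real phases. In paragraph 2 the diagonal forms are used to continue it to the Riemann sphere, where it becomes algebraic. Paragraph 3 contains the classification, and paragraph 4 the extension of Riedel's theorem.

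Paragraph 5 concerns the topology of the spectrum. Ge, Jitomirskaya and You excluded intervals at Type I energies [GJY1] and at positive Lyapunov exponent [GJY2]. Li, You and Zhou excluded them for typical analytic potentials [LYZ]. On the other hand, Argentieri and Avila have announced an analytic potential whose spectrum contains an interval (see [GJY2]). One might hope that a normal form of any positive degree forces gaps to open. Theorem 5.1 shows that this is false for every quadratic irrational $\alpha$, and for the golden mean it is false in degree five. The parameter in that example is not a Schrödinger energy. We do not decide whether every non-constant trigonometric polynomial potential has Cantor spectrum at every irrational frequency.

Several ideas come from elsewhere. Gluing local forms of a difference equation into a bundle on the sphere goes back to Birkhoff [B] and Praagman [P]; the local theory for $|q|=1$ is in [DV]. The plan resembles the straightening of polynomial-like maps [DH]. The factorization in paragraph 3 is of a kind familiar from amalgamated products [Se], and we use it as [FM] does for plane polynomial automorphisms. The closest earlier results treat monotonic cocycles [AK], cocycles of minimal acceleration [XX], and cocycles in $SO(3)$ [HPZ]. A different finite-dimensional reduction, for the dual operator, is used in [GJ].

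## 1. Invariant frames

Write $e(x)=e^{2\pi ix}$, $q=e(\alpha)$, $z=e(x)$ and $w=e^{\pi ix}$. Functions of $x$ with period one will also be regarded as functions of $z$. Except in Proposition 2.5 we assume
$$\lim_{n\to\infty}|\sin\pi\alpha n|^{-1/n}=1. \tag{1.1}$$
Let $h$ be a Laurent series without constant term, convergent on an open annulus. By (1.1), the equation $g(qz)-g(z)=h(z)$ can be solved term by term on the same annulus. This is the only use we make of (1.1).

A *cocycle* is a holomorphic map $A$ from an annulus centered at $0$ into $SL(2,\mathbb C)$. It is *real* if it is defined on some $\Omega_r=\{r^{-1}<|z|<r\}$ and is real for real $x$. A *conjugacy* from $A$ to $A'$ is a holomorphic matrix function $B$ such that
$$A'(x)=B(x+\alpha)^{-1}A(x)B(x),\qquad \det B=\pm1,\qquad B(x+1)=\pm B(x).$$
Conjugacies between real cocycles are required to be real for real $x$. Let
$$L(A,r)=\lim_{n\to\infty}\frac1n\int_0^1\log\|A(q^{n-1}re(t))\cdots A(re(t))\|\,dt .$$
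This function is invariant under conjugacy. We need two results from [A], valid for all irrational $\alpha$.

**(I)** $L(A,r)$ is a convex, piecewise affine function of $\log r$ with integer slopes.

**(II)** If it is positive and affine near $r$, then $A$ is uniformly hyperbolic on $|z|=r$. That is, $\mathbb C^2$ is the sum of two invariant line fields, the unstable and the stable one, which are uniformly exponentially contracted by backward and by forward iteration respectively. Uniform hyperbolicity persists under perturbation, and the two lines depend holomorphically on $z$ and on holomorphic parameters.

The words *slope* and *affine* will always refer to the variable $\log r$. For real $A$ we have $L(A,r)=L(A,r^{-1})$, and the right slope at $r=1$ is the *acceleration*. A real cocycle of positive acceleration is *critical* if $L(A,1)=0$. Otherwise it is non-uniformly hyperbolic.

**1.1 Lemma.** *Suppose that $L(A,r)$ is positive and affine with slope $\kappa$ for $r_0<r<r_1$. Then there are $G\ne0$ and a holomorphic frame $F=(f^+,f^-)$ of determinant one on $r_0<|z|<r_1$ such that*
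$$A(z)F(z)=F(qz)\,\mathrm{diag}(Gz^{\kappa},G^{-1}z^{-\kappa}). \tag{1.2}$$
*If $A$ belongs to a holomorphic family, then on any relatively compact subannulus $F$ and $G$ can be chosen holomorphic in the parameter, for nearby parameters.*

**Proof:** Holomorphic line bundles on an annulus, or on its product with a polydisc, are trivial. By (II) we may therefore choose generators $f^+,f^-$ of the unstable and stable lines with $\det(f^+,f^-)=1$. Write $A(z)f^+(z)=\mu(z)f^+(qz)$. The mean of $\log|\mu|$ over $|z|=r$ equals $L(A,r)$, so $\mu$ has winding number $\kappa$. Hence $\mu=Gz^\kappa e^h$, where $h$ has no constant term. Solve $g(qz)-g(z)=h(z)$ and replace $f^\pm$ by $e^{\pm g}f^\pm$. ∎

A *polynomial matrix of degree $k$*, where $k\in\{0,\frac12,1,\frac32,\dots\}$, is a function
$$M(x)=M_{-k}z^{-k}+M_{-k+1}z^{-k+1}+\dots+M_kz^k,\qquad M_k\neq0,$$
which takes values in $SL(2,\mathbb R)$ for real $x$. Here $z^{1/2}=w$. We write $[M]=M_k$ for the leading coefficient, which has rank one if $k>0$. We call $M$ **reduced** if $k$ is a positive integer and $\operatorname{tr}[M]\ne0$.

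**1.2 Lemma.** *Let $P$ be reduced of degree $\kappa$. Then*
$$L(P,r)\ge\log|\operatorname{tr}[P]|+\kappa\log r\qquad(r\geq1), \tag{1.3}$$
*with equality for large $r$. Suppose that equality holds at $r_0\ge1$. Then there is a holomorphic frame $F$ of determinant one on the disc $r_0<|z|\le\infty$ whose columns span the unstable and stable lines. It satisfies*
$$f^+(\infty)\in\operatorname{im}[P],\qquad f^-(\infty)\in\ker[P],\qquad P(z)f^+(z)=z^\kappa\mu(z)f^+(qz),$$
*with $\mu$ holomorphic and without zeros on that disc. This holds for every irrational $\alpha$. Under (1.1), $\mu$ can be taken constant.*

**Proof:** The matrix $z^{-\kappa}P(z)$ is holomorphic at $\infty$, where it has the eigenvalues $\operatorname{tr}[P]$ and $0$. For large $|z|$ its projective action therefore contracts a small disc around $\operatorname{im}[P]$ into itself. Iteration gives an invariant line which is holomorphic near $\infty$, including that point. The same argument for $z^{-\kappa}P^{-1}$ gives an invariant line with the value $\ker[P]$ at $\infty$.

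On the first line the multiplier is $z^\kappa\mu$ with $\mu(\infty)=\operatorname{tr}[P]$. So these are the unstable and stable lines, and equality holds in (1.3) for large $r$. Convexity gives (1.3), and shows that equality at $r_0$ implies equality for all $r\ge r_0$. By (II) the two lines extend to $|z|>r_0$, and we choose generators on this disc. Finally, the constant multiplier is obtained as in Lemma 1.1, since $\log\mu$ is a power series in $z^{-1}$. ∎

Inequality (1.3) is Herman's bound [H]. We call a reduced matrix **sharp** if equality holds at $r=1$. A sharp matrix of degree $\kappa$ has acceleration $\kappa$.

## 2. The polynomial model

By Grothendieck's theorem [Gr], a holomorphic vector bundle of rank two and degree $2j$ on the Riemann sphere is isomorphic to $\mathcal O(j+m)\oplus\mathcal O(j-m)$ for some $m\ge0$. We call the bundle *balanced* if $m=0$. If $m>0$, the first summand is the only line subbundle of maximal degree. We also use the fact that a global frame of one member of a holomorphic family of bundles extends holomorphically to the nearby members. This is the openness of the big cell in Birkhoff's factorization ([PS], Chapter 8).

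The following lemma will give the exact degree of the model. A *lift* to a bundle $\mathcal V$ means a holomorphic family of linear isomorphisms $\mathcal V_z\to\mathcal V_{qz}$.

**2.1 Lemma.** *Let $\mathcal V$ be a bundle of rank two on $\mathbb C^*$ with a lift $A$. Let $\mathcal V_j$, $j\in\mathbb Z$, be extensions of $\mathcal V$ to the sphere such that $\deg\mathcal V_j=2j$ and $\mathcal V_j\subset\mathcal V_{j+1}$ as sheaves. Suppose that $A$ maps $\mathcal V_0$ isomorphically onto some $\mathcal V_d$ twisted by a divisor supported in $\{0,\infty\}$. If no $\mathcal V_j$ is balanced, then the maximal line subbundle of $\mathcal V_0$ is invariant under $A$ over $\mathbb C^*$.*

**Proof:** Let $\ell_j$ be the maximal line subbundle of $\mathcal V_j$. Then $\deg\ell_j\ge j+1$, while $\deg(\mathcal V_{j+1}/\ell_{j+1})\le j$. Hence the natural map $\ell_j\to\mathcal V_{j+1}/\ell_{j+1}$ is zero, and all the $\ell_j$ agree over $\mathbb C^*$. Maximal subbundles are preserved by isomorphisms and by twists. Thus $A\ell_0=\ell_d=\ell_0$ over $\mathbb C^*$. ∎

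With paragraph 5 in mind, we state the main step for bundles. A *real bundle cocycle* on $\Omega_r$ is a holomorphic bundle $\mathcal V$ of rank two with the following data:

- a nowhere vanishing holomorphic area form $\det$ on the fibres;
- a lift $A$ which preserves $\det$;
- an antiholomorphic involution, antilinear from $\mathcal V_z$ to $\mathcal V_{1/\bar z}$, which commutes with $A$ and conjugates $\det$.

The involution acts on sections by $f\mapsto f^*$, and $f$ is called real if $f^*=f$. For an ordinary real cocycle, $f^*(x)=\overline{f(\bar x)}$. Note that $w^*=w^{-1}$.

**2.2 Proposition.** *Suppose that a real bundle cocycle on $\Omega_{r_1}$ has a frame $F$ of determinant one on $r_0<|z|<r_1$, where $r_0\geq1$, which satisfies (1.2) with $\kappa\ge1$. Then it has a real frame $B$ on $\Omega_{r_1}$, with $\det B=1$ and $B(x+1)=\pm B(x)$, in which the matrix $P$ of $A$ is reduced of degree $\kappa$. Equality holds in (1.3) for $r\ge r_0$.*

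*Suppose that the data depend holomorphically on $t\in\mathbb C^N$, and that the involution covers $t\mapsto\bar t$. Then near any real $t$ we can choose $B$ and $P$ holomorphic in $t$ and real for real $t$.*

**Proof:** Extend $\mathcal V$ by declaring $F$ to be a frame on all of $r_0<|z|<\infty$, and $F^*$ to be a frame on $0<|z|<r_0^{-1}$. Extend $A$ by (1.2) and by its reflection
$$A(z)F^*(z)=F^*(qz)\,\mathrm{diag}(\bar Gz^{-\kappa},\bar G^{-1}z^{\kappa}). \tag{2.1}$$
This gives a real bundle cocycle on $\mathbb C^*$. Let $\mathcal V_j$ be its extension to the sphere with the local frames
$$F\,\mathrm{diag}(z^j,1)\ \text{ at }\infty,\qquad F^*\,\mathrm{diag}(z^{-j},1)\ \text{ at }0 .$$
Then $\mathcal V_j\subset\mathcal V_{j+1}$. The section of $\bigwedge^2\mathcal V_j$ which has unit area over $\mathbb C^*$ has order $j$ at $0$ and at $\infty$, so $\deg\mathcal V_j=2j$. By (1.2) and (2.1), $A$ maps $\mathcal V_0$ onto $\mathcal V_{2\kappa}$ twisted by $-\kappa(0)-\kappa(\infty)$.

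We claim that some $\mathcal V_j$ is balanced. If not, the maximal subbundle $\ell$ of $\mathcal V_0$ is invariant, by Lemma 2.1. Near $\infty$ it is spanned either by $f^+$, or by $yf^++f^-$ with $y$ meromorphic at $\infty$. In the second case invariance gives
$$y(qz)=G^2z^{2\kappa}y(z),$$
and a comparison of orders at $\infty$ shows that $y=0$. So $\ell$ is spanned near $\infty$ by a column of $F$. Being unique, $\ell$ is preserved by the involution. Hence it is spanned near $0$ by the corresponding column of $F^*$.

Choose a generator $\sigma$ of $\ell$ on $\mathbb C^*$ and write $A\sigma(z)=\nu(z)\sigma(qz)$. By (1.2) and (2.1), $\nu$ has winding number $\pm\kappa$ on large circles and $\mp\kappa$ on small circles. This is impossible, since $\nu$ has neither zeros nor poles in $\mathbb C^*$. The claim follows.

Fix $j$ with $\mathcal V_j$ balanced. Its twist by $-j(\infty)$ is trivial. Multiply a global frame of this twist by $w^j$, and call the result $B$. Then
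$$B=F\,\mathrm{diag}(w^j,w^{-j})H_\infty\ \text{ near }\infty,\qquad B=F^*\,\mathrm{diag}(w^{-j},w^{j})H_0\ \text{ near }0,$$
where $H_\infty$ and $H_0$ are holomorphic and invertible at $\infty$ and $0$ respectively. The frame $B^*$ has the same form. Therefore $B^{-1}B^*$ and $\det B$ are holomorphic on the sphere, and hence constant. In particular the span of the columns of $B$ is invariant under $*$. After multiplying $B$ on the right by a constant matrix, we may assume $B^*=B$ and $\det B=1$.

The matrix $P(x)=B(x+\alpha)^{-1}AB(x)$ is real and holomorphic on $\mathbb C^*$. Near $\infty$ it equals
$$H_\infty(qz)^{-1}\,\mathrm{diag}(G_jz^\kappa,G_j^{-1}z^{-\kappa})\,H_\infty(z),\qquad G_j=Ge^{-\pi ij\alpha}.$$
So $P$ has a pole of order $\kappa$ at $\infty$, and by reality also at $0$. Moreover $\operatorname{tr}[P]=G_j\ne0$. On $|z|>r_0$ the frame $F$ diagonalizes the cocycle, which gives $L(P,r)=\log|G|+\kappa\log r$ there, and at $r_0$ by continuity.

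In a family, the same $j$ serves for all nearby parameters, and $B$ can be chosen holomorphic in $t$. Normalize $B$ at $x=0$ to be a frame of determinant one which is holomorphic in $t$ and real for real $t$. Then $\det B=1$, and for real $t$ the constant $B^{-1}B^*$ is the identity. ∎

**2.3 Theorem.** *Let $A$ be a real cocycle on $\Omega_{r_1}$. Suppose that $L(A,r)$ is affine with slope $\kappa\ge1$ for $r_0<r<r_1$, where $r_0\geq1$. Then $A$ is conjugate on $\Omega_{r_1}$ to a reduced polynomial matrix of degree $\kappa$ for which (1.3) is an equality when $r\geq r_0$.*

*In particular, every analytic $A:\mathbb R/\mathbb Z\to SL(2,\mathbb R)$ of acceleration $\kappa\ge1$ is analytically conjugate to a sharp polynomial matrix $P$ of degree $\kappa$, and its Lyapunov exponent equals $\log|\operatorname{tr}[P]|$.*

**Proof:** On $(r_0,r_1)$ the function $L(A,r)$ is non-negative and strictly increasing, hence positive. Apply Lemma 1.1 and Proposition 2.2. For the second assertion, (I) allows us to take $r_0=1$ and $r_1$ close to $1$. ∎

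Consider now the operators and transfer matrices
$$(h(x)\xi)_n=\xi_{n+1}+\xi_{n-1}+v(x+n\alpha)\xi_n,\qquad A_E(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}. \tag{2.2}$$

**2.4 Corollary.** *Let $v$ be real analytic and $E_0\in\mathbb R$. Suppose that $L(A_{E_0},r)$ has slope $\kappa\ge1$ on some interval of radii within the annulus of analyticity of $v$. Then for real $E$ near $E_0$ the cocycle $A_E$ is conjugate to a reduced polynomial matrix $P_E$ of degree $\kappa$. Both $P_E$ and the conjugacy are analytic in $(E,x)$.*

**Proof:** Use the assertions about parameters in Lemma 1.1 and Proposition 2.2. ∎

The corollary covers a full neighborhood of $E_0$, including any gaps and subcritical energies in it. In that neighborhood the Lyapunov exponent, uniform hyperbolicity and the growth of all solutions at every phase can be read off from the curve $E\mapsto P_E$.

**2.5 Proposition.** *If the irrational number $\alpha$ violates (1.1), then some real cocycle of acceleration one is not conjugate to any reduced matrix of degree one.*

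**Proof:** There are $\delta>0$ and an infinite set $\mathcal N\subset\mathbb N$ such that $|q^n-1|\le e^{-\delta n}$ for $n\in\mathcal N$. Let
$$\varphi=\sum_{n\in\mathcal N}|q^n-1|(z^n+z^{-n}),$$
and let $A(x)$ be the rotation by the angle $2\pi x+\varphi(x)$. A constant matrix diagonalizes $A$, with entries $(ze^{i\varphi})^{\pm1}$. Thus $L(A,r)=|\log r|$.

Suppose that $A$ is conjugate to a reduced $P$ of degree one. Then $L(P,r)$ has slope one both for $r$ slightly larger than $1$ and for large $r$, so $P$ is sharp. Comparing the multipliers on the unstable lines, we get
$$e^{i\varphi(x)}=\mu(z)\,c(x+\alpha)/c(x)$$
on some annulus $1<|z|<r_1$. Here $\mu$ is as in Lemma 1.2, and $c=w^je^g$ with $j\in\mathbb Z$ and $g=\sum g_nz^n$ holomorphic on this annulus. Since $\log\mu$ contains no positive powers of $z$, we find $|g_n|=1$ for all $n\in\mathcal N$. Then the series for $g$ diverges on $|z|>1$, a contradiction. ∎

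## 3. The classification

Put
$$R(t)=\begin{pmatrix}\cos t&-\sin t\\ \sin t&\cos t\end{pmatrix},\qquad T(p)=\begin{pmatrix}1&p\\0&1\end{pmatrix},\qquad D(a)=\begin{pmatrix}e^a&0\\0&e^{-a}\end{pmatrix}.$$
A polynomial matrix is *elementary* if it has one of the forms
$$K\,R(\pm\pi x)\,K',\qquad K\,T(p(x))\,K', \tag{3.1}$$
where $K,K'\in SL(2,\mathbb R)$ and $p$ is a non-constant real trigonometric polynomial of period one. The first kind has degree $\frac12$. The second kind has degree $\deg p$, and up to constant factors it is a Schrödinger matrix.

A product of polynomial matrices is *additive* if its degree is the sum of the degrees of the factors. Equivalently, the product of the leading coefficients is not zero.

**3.1 Lemma.** *Every non-constant polynomial matrix $M$ is an additive product $S_n\cdots S_1$ of elementary matrices. The number $n$ is determined by $M$, and each partial product $S_i\cdots S_1$ is determined up to a constant factor on the left.*

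**Proof:** By induction on the degree, it suffices to show that there is an additive product $M=M'S$ with $S$ elementary, and that $S$ is unique up to a constant on the left. In such a product $\ker[S]=\ker[M]$. This line is non-real when $S$ is of the first kind, and real when $S$ is of the second kind.

Suppose that $\ker[M]$ is non-real. The kernels of $[R(\pm\pi x)]$ are spanned by $(1,\pm i)^t$, and every non-real line is the image of one of these under $SL(2,\mathbb R)$. So there is an $S$ of the first kind with $\ker[S]=\ker[M]$. The matrix $[S^{-1}]$ is the adjugate of $[S]$, and its image is $\ker[S]$. Hence $[M][S^{-1}]=0$, and $MS^{-1}$ has degree $\deg M-\frac12$. The same computation shows that $\tilde SS^{-1}$ is constant for any other choice $\tilde S$.

Suppose that $\ker[M]$ is real. After multiplying $M$ on the right by a constant, we may assume that this line is the first coordinate axis. The columns of $M$ then satisfy $\deg c_1<\deg c_2$. Since $\det M=1$, their leading vectors are proportional. We can therefore lower the degree of $c_2$ by subtracting $(bz^k+\bar bz^{-k})c_1$, where $k=\deg c_2-\deg c_1$ and $b\in\mathbb C$. Repeating this step, we obtain a real $p$ with
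$$\deg(c_2-pc_1)\le\deg c_1. \tag{3.2}$$
Then $M=M'T(p)$ is additive.

Conversely, any admissible $S$ is a constant times some $T(\tilde p)$, because the matrix $K'$ in (3.1) must be upper triangular. Additivity means that the first column of $MT(-\tilde p)$ has the full degree of that matrix. This is (3.2) for $\tilde p$. Hence $\deg((p-\tilde p)c_1)\le\deg c_1$, and $p-\tilde p$ is constant. ∎

Let $P=S_n\cdots S_1$ be such a factorization of a reduced matrix. Define $S_i$ for all $i\in\mathbb Z$ by $S_{i+n}(x)=S_i(x+\alpha)$. A **rearrangement** of $P$ is a matrix
$$K\,S_{m+n}\cdots S_{m+1}\,K^{-1},\qquad m\in\mathbb Z,$$
where $K$ is a real constant matrix with $\det K=\pm1$.

Since $\operatorname{tr}[P]\ne0$, all iterates
$$P^{(N)}(x)=P(x+(N-1)\alpha)\cdots P(x)=S_{Nn}\cdots S_1$$
are additive. So every product of consecutive $S_i$ is additive, and every rearrangement is reduced. By Lemma 3.1, the set of rearrangements does not depend on the chosen factorization, and rearrangement is an equivalence relation.

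**3.2 Theorem.** *Let $P$ and $P'$ be reduced, and suppose that (1.3) is an equality at $r_0\ge1$ for both. Then $P$ and $P'$ are conjugate on some $\Omega_{r_1}$ with $r_1>r_0$ if and only if $P'$ is a rearrangement of $P$. Every such conjugacy is a trigonometric polynomial.*

**Proof:** The passage from $m$ to $m+1$ is a conjugation by $S_{m+1}^{-1}$. So rearrangements are conjugate.

Conversely, let $C(x+\alpha)P(x)=P'(x)C(x)$ on $\Omega_{r_1}$. After a constant conjugation of $P'$ we may assume $\det C=1$. Let $F,F'$ be the frames of Lemma 1.2, with multipliers $Gz^\kappa$ and $G'z^{\kappa'}$. A conjugacy preserves the unstable and stable lines. Therefore
$$C=F'\,\mathrm{diag}(c,c^{-1})\,F^{-1},\qquad Gz^\kappa c(x+\alpha)=G'z^{\kappa'}c(x) \tag{3.3}$$
on $r_0<|z|<r_1$, where $c$ has no zeros and $c(x+1)=\pm c(x)$.

Winding numbers give $\kappa=\kappa'$. Expand $c$ in powers of $w$. Since the numbers $e^{\pi ij\alpha}$ are distinct, (3.3) forces $c=c_0w^j$ for a single integer $j$. Now (3.3) continues $C$ to all $|z|>r_0$ with the bound $O(|z|^{|j|/2})$ at $\infty$, and reality continues it to small $|z|$. So $C$ is a polynomial matrix of degree $|j|/2$.

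If $j=0$, then $C$ is constant and we are done. Otherwise we may assume $j>0$, by exchanging $P$ and $P'$. Then (3.3) shows that $\ker[C]$ is spanned by $f^-(\infty)$. Thus
$$\ker[C]=\ker[P]\ne\operatorname{im}[P].$$
It follows that the left side of
$$C(x+N\alpha)P^{(N)}(x)=P'^{(N)}(x)C(x)$$
is additive. The right side has the same sum of degrees, so it is additive too. Let $m$ be the number of elementary factors of $C$, and take $Nn\ge m$. Lemma 3.1 gives $C=KS_m\cdots S_1$ with $K$ constant. Hence
$$P'=C(x+\alpha)\,P\,C^{-1}=K\,S_{m+n}\cdots S_{m+1}K^{-1}.\qquad∎$$

Theorems 2.3 and 3.2, with $r_0=1$, combine to give the main result.

**3.3 Theorem.** *Assume (1.1) and let $\kappa\ge1$. The analytic conjugacy classes of analytic cocycles $\mathbb R/\mathbb Z\to SL(2,\mathbb R)$ of acceleration $\kappa$ correspond bijectively to the sharp polynomial matrices of degree $\kappa$, taken up to rearrangement.*

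**Remarks.** 1) Each class contains at most $2\kappa$ sharp matrices, up to constant conjugation and translation of $x$ by multiples of $\alpha$. Indeed $n\le2\kappa$, and replacing $m$ by $m+n$ translates $x$ by $\alpha$.

2) For a Schrödinger matrix with a non-constant trigonometric polynomial potential we have $n=1$. Taking traces, we see that two sharp matrices of this kind are conjugate only if $E'-v'(x)=E-v(x+m\alpha)$ for some $m$. For example, the almost Mathieu cocycles at two different points of the spectrum are never analytically conjugate when the coupling is critical or supercritical.

Following [GJY1], a real energy $E$ is of *Type I* if the first positive slope of $L(A_E,r)$ equals one. This includes all energies of acceleration one, as well as some subcritical energies.

**3.4 Corollary.** *Let $v$ be real analytic and let $E$ be of Type I. Then $A_E$ is analytically conjugate to one of the matrices*
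$$\begin{pmatrix}E'-2\lambda\cos(2\pi x+\varphi)&-1\\1&0\end{pmatrix},\qquad D(b/2)\,R(\psi-\pi x)\,D(a)\,R(\varphi+\pi x)\,D(b/2), \tag{3.4}$$
*with $\lambda,a,b>0$ and $E',\varphi,\psi\in\mathbb R$. If the acceleration is one, the Lyapunov exponent is $\log\lambda$ or $\log(\sinh a\,\sinh b)$ respectively.*

**Proof:** Theorem 2.3 gives a reduced model $P$ of degree one. It has either one factor of the second kind or two factors of the first kind.

In the former case we may take $P=KT(p)$. Here $k=K_{21}\ne0$, since $P$ is reduced. So $K=T(p_1)WT(p_2)$, with constants $p_1,p_2$ and
$$W=\begin{pmatrix}0&-1/k\\k&0\end{pmatrix}.$$
Thus $P$ is conjugate to $WT(p+p_1+p_2)$. Exchanging and rescaling the coordinates gives the first form.

In the latter case we may take $P=K_2R(\pm\pi x)K_1R(\pi x)$, after a conjugation by a constant of determinant $\pm1$. The loop $A_E$ is homotopic to a constant, and so is $P$. Hence the sign is negative. Write each $K_i$ as a diagonal matrix between two rotations. A constant conjugation then gives the second form with $a,b\ge0$.

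The leading coefficients of $R(\pm\pi x)$ are the orthogonal projections onto $(1,\mp i)^t$. Between the corresponding unit vectors, $D(a)$ has the matrix element $\sinh a$. Hence $|\operatorname{tr}[P]|=\sinh a\,\sinh b$, and $a,b>0$. ∎

**3.5 Corollary.** *Let $v$ be real analytic, not necessarily even, and let $E$ be of Type I. Then there are $c\in\mathbb R$ and an analytic map $\Theta:\mathbb R/\mathbb Z\to GL(2,\mathbb R)$ with the following property. If $Y_n$ solves $Y_{n+1}=A_E(x+n\alpha)Y_n$, then*
$$n\longmapsto\Theta(x-n\alpha)\,Y_{-n}$$
*solves the same equation at the phase $c-x$. In particular, $E$ is an eigenvalue of $h(x)$ if and only if it is an eigenvalue of $h(c-x)$.*

**Proof:** Let $B$ be a conjugacy from $A_E$ to a matrix $Q$ in (3.4), and let $J$ exchange the two coordinates. Direct multiplication gives
$$JQ(x)^{-1}J=Q(c_0-x),$$
with $c_0=-\varphi/\pi$ for the first form and $c_0=(\psi-\varphi)/\pi$ for the second. So if $Z_n$ solves the equation for $Q$ at the phase $x$, then $JZ_{-n}$ solves it at the phase $c_0+\alpha-x$. Put $c=c_0+\alpha$ and $\Theta(x)=B(c-x)JB(x)^{-1}$. ∎

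## 4. Eigenvectors at complex phases

We now allow $v$, $E$ and $x$ in (2.2) to be complex. In this paragraph the model is the operator with a single exponential potential, which was studied by Sarnak [S].

**4.1 Theorem.** *Let $v$ be holomorphic near the circle $|z|=r$. Suppose that $L=L(A_E,r)>0$, and that $L(A_E,\cdot)$ has left slope $0$ and right slope $1$ at $r$. Then the points $z=e(x)$ of this circle for which $E$ is an eigenvalue of $h(x)$ on $\ell^2(\mathbb Z)$ form exactly one orbit $\{q^kz_0\mid k\in\mathbb Z\}$. The eigenvectors satisfy*
$$\limsup_{|n|\to\infty}|\xi_n|^{1/|n|}\le e^{-L}.$$

**Proof:** Lemma 1.1 gives a frame $F_0$ just inside the circle, with multipliers $t^{\pm1}$ and $|t|=e^L$. It also gives a frame $F$ just outside, with multipliers $(Gz)^{\pm1}$. Use these frames to extend the cocycle to $\mathbb C^*$, as in Proposition 2.2. Let $\mathcal V_j$ have the frame $F_0$ at $0$ and the frame $F\,\mathrm{diag}(z^{2j},1)$ at $\infty$. The hypotheses of Lemma 2.1 hold with $d=1$.

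An invariant line subbundle of $\mathcal V_0$ would be spanned near $\infty$ by a column of $F$, as before. It would be spanned near $0$ by a column of $F_0$, because $y(qz)=t^2y(z)$ has no non-zero meromorphic solution when $|t|>1$. Its multiplier would then have winding number $\pm1$ on large circles and $0$ on small circles, which is impossible. So some $\mathcal V_j$ is balanced.

In a global frame of its twist by $-j(\infty)$, the cocycle becomes $P_0+P_1z$. Its determinant is one, $\operatorname{tr}P_0=t+t^{-1}$, and $P_1$ has rank one and non-zero trace. Conjugate $P_1$ to $\mathrm{diag}(-\gamma,0)$. The determinant condition makes the lower right entry of $P_0$ vanish. A constant diagonal conjugation now gives
$$\begin{pmatrix}t+t^{-1}-\gamma z&-1\\1&0\end{pmatrix},\qquad |\gamma|r=|G|r=|t| .$$

The conjugacy and its inverse are bounded on $|z|=r$, so it suffices to treat this matrix. For $\xi\in\ell^2(\mathbb Z)$ let $\hat\xi(y)=\sum\xi_ny^n$ on $|y|=1$. The eigenvalue equation reads
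$$\gamma z\,\hat\xi(qy)=t\,(1-y/t)(1-1/(ty))\,\hat\xi(y).$$
By (1.1) there is a function $g$, holomorphic on $|t|^{-1}<|y|<|t|$, with
$$g(qy)-g(y)=\log(1-y/t)+\log(1-1/(ty)).$$
The equation says that $e^{-g}\hat\xi$ is an $L^2$ eigenfunction of the rotation $y\mapsto qy$, with eigenvalue $t/(\gamma z)$. There is a non-zero solution exactly when $t/(\gamma z)=q^k$ for some $k\in\mathbb Z$. In that case $\hat\xi$ is a multiple of $y^ke^{g}$, whose Laurent coefficients decay at the stated rate. ∎

**Remark.** Take $v=\beta(z+z^{-1})$ and $r=\delta>1$, with $\beta\delta>1$. Since $v$ is even, $L(A_E,r)=L(A_E,r^{-1})$. For large $r$ the exponent is $\log(\beta r)$. So the only slopes for $r>1$ are $0$ and $1$, and $L(A_E,\delta)\geq\log(\beta\delta)>0$. A uniformly hyperbolic $A_E$ gives a bounded Green's function. Hence, by (II), every $E$ in the spectrum satisfies the hypothesis of the theorem, with $L=\log(\beta\delta)$. This recovers Proposition 2.9 of [R].

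## 5. The case of a quadratic irrational

If a Schrödinger cocycle is conjugate to a constant rotation for all $E$ in an interval, then that interval contains no gap. We show that a family of reduced matrices can behave in this way.

**5.1 Theorem.** *Let $\alpha$ be a real irrational root of $a\alpha^2+b\alpha+d=0$, where $a,b,d$ are integers and $a\neq0$. Let $\Delta=b^2-4ad$. Every real number has a neighborhood $I$ on which there are reduced polynomial matrices $P_\theta$ of degree $\Delta$ and real conjugacies $C_\theta$, both analytic in $(\theta,x)\in I\times\mathbb R$, such that*
$$P_\theta(x)=C_\theta(x+\alpha)^{-1}R(\pi\theta)\,C_\theta(x).$$

Thus $L(P_\theta,r)$ vanishes near $r=1$ and has a first positive slope at a finite radius, as it does in the spectrum of the subcritical almost Mathieu operator. Nevertheless the rotation number passes through a dense set of resonances and no gap opens. For $\alpha=(\sqrt5-1)/2$ the degree is five.

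**Proof:** We restrict a system in two variables to lines of irrational slope. The Appendix provides matrices $N_{m,n}(\xi,\eta)$ which form a cocycle over the translations $(\xi,\eta)\mapsto(q^m\xi,q^n\eta)$ of $(\mathbb C^*)^2$. They have the following properties.

(i) $\det N_{m,n}=\eta^{-m}\xi^{-n}q^{-mn}$.

(ii) For small $|\xi|$ and $|\eta|$ there is a holomorphic matrix $\Phi$ with $\det\Phi=1$ and
$$N_{m,n}\Phi=\Phi(q^m\xi,q^n\eta)\,\mathrm{diag}(1,\det N_{m,n}).$$

(iii) For small $|\xi/\eta|$ and $|1/\eta|$ there is a holomorphic vector $X$ without zeros such that
$$N_{m,n}X=(-\eta)^{-n}q^{-n(n-1)/2}X(q^m\xi,q^n\eta).$$

Changing the signs of $a,b,d$ if necessary, we have
$$c:=2a\alpha+b=\sqrt\Delta>1,\qquad c\alpha=-b\alpha-2d .$$
Substitute $\xi=e(s)$ and $\eta=e(cs+\theta)$, where $s\in\mathbb C$ and $\theta$ lies in a small disc with real center. The translations $s\mapsto s+1$ and $s\mapsto s+\alpha$ correspond to $(m,n)=(0,2a)$ and $(1,-b)$. This is where we need $\alpha$ to be quadratic.

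Let $\gamma(s)=e(as^2/2)$ and define
$$M_1(s)=\frac{\gamma(s+1)}{\gamma(s)}N_{0,2a},\qquad M_\alpha(s)=e(\theta/2)\,\frac{\gamma(s+\alpha)}{\gamma(s)}N_{1,-b}.$$
By (i), $\det N_{0,2a}=e(-2as)$ and $\det N_{1,-b}=e(-2a\alpha s-\theta+b\alpha)$. Since $a\alpha^2+b\alpha$ is an integer, $\det M_1=\det M_\alpha=1$. The cocycle property gives
$$M_1(s+\alpha)M_\alpha(s)=M_\alpha(s+1)M_1(s).$$
Let $\mathcal W$ be the bundle on $\mathbb C/\mathbb Z$ whose sections are the functions with $f(s+1)=M_1(s)f(s)$. Then $M_\alpha$ defines an area-preserving lift $A$ to $\mathcal W$, which depends holomorphically on $\theta$. We examine it at the two ends of the cylinder.

For $\operatorname{Im}s>\tau$, with $\tau$ large, (ii) applies. Put $\Psi=\Phi\,\mathrm{diag}(\gamma,\gamma^{-1})$. Then
$$M_1\Psi(s)=\Psi(s+1),\qquad M_\alpha\Psi(s)=\Psi(s+\alpha)\,\mathrm{diag}(e^{\pi i\theta},e^{-\pi i\theta}).$$
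So $\Psi$ is a frame of $\mathcal W$. After multiplying it on the right by a fixed matrix in $SL(2,\mathbb C)$, we may assume that the matrix of $A$ in this frame is $R(\pi\theta)$.

For $\operatorname{Im}s$ large and negative, (iii) applies, because $c>1$. Put
$$f^+(s)=\gamma(s)\,e(-acs^2+ks)\,X,\qquad k=ac-2a\theta-a(2a-1)\alpha .$$
By (iii) and the choice of $k$, we have $M_1f^+(s)=f^+(s+1)$. Since $bc+2ac\alpha=c^2=\Delta$, we also have
$$M_\alpha f^+(s)=\mu(s)f^+(s+\alpha),\qquad\mu(s)=G(\theta)\,e(\Delta s),$$
where $G$ is holomorphic and has no zeros.

Choose an annulus at this end on which $|\mu|\ge2$. Its product with the parameter disc is a Stein manifold, so it carries a section $f$ with $\det(f^+,f)=1$. Write
$$Af(s)=\nu(s)f^+(s+\alpha)+\mu(s)^{-1}f(s+\alpha).$$
The equation $y(s)=\mu(s)^{-2}y(s+\alpha)-\mu(s)^{-1}\nu(s)$ has a holomorphic solution, obtained by iteration. With $f^-=f+yf^+$, the frame $(f^+,f^-)$ satisfies (1.2) with $\kappa=\Delta$.

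It remains to make the cocycle real. Put $x=s-i(\tau+1)$ and keep the part of $\mathcal W$ over $\operatorname{Im}x<1$. Over $\operatorname{Im}x>-1$ take its mirror image, whose fibre at $(\theta,x)$ is the complex conjugate of the fibre of $\mathcal W$ at $(\bar\theta,\bar x)$. Glue the two bundles over $|\operatorname{Im}x|<1$ by identifying $\Psi$ with its mirror image. Both lifts have the matrix $R(\pi\theta)$ in this frame, so they agree.

The result is a holomorphic family of real bundle cocycles, in which $\Psi$ is a real frame. Proposition 2.2 provides a real frame $B$ in which $A$ is a reduced matrix $P_\theta$ of degree $\Delta$. Take $C_\theta=\Psi^{-1}B$. ∎

**Remark.** We do not know whether such a family exists for any $\alpha$ which is not quadratic.

## Appendix

We construct the system used in paragraph 5. It consists of the contiguity relations of the Hahn–Exton $q$-Bessel function, written in symmetric variables (compare [KS]).

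**A1.** Let
$$U=\begin{pmatrix}1&\xi\\-1/\eta&(1-\xi)/\eta\end{pmatrix},\qquad V=\begin{pmatrix}1&\eta\\-1/\xi&(1-\eta)/\xi\end{pmatrix}.$$
Then
$$V(q\xi,\eta)U(\xi,\eta)=\begin{pmatrix}0&1\\-\dfrac1{q\xi\eta}&\dfrac{1-\xi-\eta}{q\xi\eta}\end{pmatrix}=U(\xi,q\eta)V(\xi,\eta).$$
So $N_{1,0}=U$ and $N_{0,1}=V$ generate a cocycle over $\mathbb Z^2$. Property (i) follows from $\det U=\eta^{-1}$ and $\det V=\xi^{-1}$.

Let $(q)_m=\prod_{j=1}^m(1-q^j)$. For quadratic $\alpha$ there is a $\delta>0$ such that the points $j\alpha$, $0\le j\le m$, are $\delta/m$-separated modulo one. Hence
$$|(q)_m|\ge m!\,(\delta/2m)^m\ge(\delta/2e)^m .$$
The series below therefore converge when their variables are small. Their functional equations follow by comparing coefficients. Functions written without arguments are evaluated at $(\xi,\eta)$.

**A2.** The symmetric series
$$\phi=\sum_{m,n\ge0}\frac{(-1)^{m+n}q^{(m+n)(m+n-1)/2}}{(q)_m(q)_n}\,\xi^m\eta^n$$
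satisfies
$$\phi(q\xi,\eta)=\phi+\xi\,\phi(q\xi,q\eta),\qquad\phi(\xi,q\eta)=\phi+\eta\,\phi(q\xi,q\eta).$$
Hence the column $Y=(\phi,\phi(q\xi,q\eta))^t$ satisfies $UY=Y(q\xi,\eta)$ and $VY=Y(\xi,q\eta)$.

Let $\chi$ be the same series with $q^{-1}$ in place of $q$, evaluated at $(\xi/q,\eta/q)$. Put $\chi_1=-q^{-1}\xi\eta\,\chi(\xi/q,\eta/q)$. The functional equations for $q^{-1}$ give
$$\chi_1=\eta\bigl(\chi-\chi(\xi/q,\eta)\bigr)=\xi\bigl(\chi-\chi(\xi,\eta/q)\bigr),\qquad \chi(q\xi,\eta)-\chi=-\xi\,\chi(\xi,\eta/q).$$
So the row $Z=(\chi,\chi_1)$ satisfies $Z(q\xi,\eta)U=Z$, and by symmetry $Z(\xi,q\eta)V=Z$.

The power series $ZY$ is invariant under both translations. It therefore equals its value at the origin, which is $1$. Let $\Phi$ have the columns $Y$ and $(-\chi_1,\chi)^t$. Then $\det\Phi=1$, and the second column spans the invariant line $\ker Z$. Taking determinants identifies its multiplier, which proves (ii).

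**A3.** The series
$$\omega=\sum_{k,l\ge0}\frac{q^{\,l-kl}}{(q)_k(q)_l}\,(\xi/\eta)^k\eta^{-l}$$
satisfies
$$\omega-\omega(q\xi,\eta)=(\xi/\eta)\,\omega(q\xi,q\eta),\qquad\omega(q\xi,q\eta)-\omega=\eta^{-1}\omega(\xi,q\eta).$$
Hence $X=(\omega,-\eta^{-1}\omega(q\xi,q\eta))^t$ satisfies
$$UX=X(q\xi,\eta),\qquad VX=-\eta^{-1}X(\xi,q\eta).$$
When $\xi/\eta$ and $1/\eta$ are small, $\omega$ is close to $1$, so $X$ has no zeros. Iteration gives (iii).
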